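# Conformal dimension of Weierstrass graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the graphs of the functions $\sum_{n\ge0}\lambda^n\phi(b^nx)$ with $\phi$ periodic and real analytic, which are repellers of skew expanding maps. We prove that no quasisymmetric map lowers their Hausdorff dimension. In particular, the graph of the classical Weierstrass function has conformal dimension $2+\log\lambda/\log b$ for every integer $b\ge2$ and every $\lambda\in(1/b,1)$.

Using rectangles with two time scales, we first reduce the problem to a uniform estimate on level sets. We then obtain this estimate from an entropy argument on pairs of merging orbits.

The reduction also shows that the graph of fractional Brownian motion is minimal for conformal dimension, for every Hurst index.

**Keywords:** conformal dimension, Weierstrass function, skew expanding map, entropy, local time.

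## 1 Introduction

### 1.1 General background and motivations

The conformal dimension of a metric space, introduced by Pansu [Pan], is the infimum of the Hausdorff dimensions of its quasisymmetric images. A space is called *minimal* when this infimum equals its own Hausdorff dimension. Minimality is usually proved with a large family of curves, as in [BT]. The graph of a continuous function is a single arc and contains no such family.

Hakobyan [Hak] showed that suitable Cantor sets can play the part of the curves. With this idea Binder, Hakobyan and Li [BHL] proved that the Brownian graph and the Bedford–McMullen carpets with uniform fibres are minimal. They also constructed minimal graphs of every dimension in $[1,2]$. In these examples the level sets are controlled by a grid with equal rows, or by the special properties of Brownian motion. See [Mac, KOR] for the conformal Assouad dimension of carpets, and [Tys] for a recent survey.

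Neither form of control is available for the Weierstrass function $\sum\lambda^n\cos(2\pi b^nx)$. After work of Ledrappier [Led] and of Barański, Bárány and Romanowska [BBR], Shen [She] proved that its graph has Hausdorff dimension $2+\log\lambda/\log b$. Ren and Shen [RS] extended this to analytic $\phi$. To our knowledge, the conformal dimension was not known for any value of the parameters. The dimension theorem does not decide it: that theorem describes typical level sets, whereas a quasisymmetric map can concentrate length on exceptional ones.

We determine the conformal dimension for all parameters. Our factorisation (12) resembles the *multi-temporal Markov approximation* of Leplaideur and Saussol [LS]. For a skew expanding map, they replace a ball by the intersection of a cylinder and a strip, with one depth for each Lyapunov direction. Its mass is then the mass of the cylinder times a mass for the projected measure. In [LS] the projected measure is Gibbs, and the factorisation leads to a central limit theorem. Here the base is the faster direction, so one has to project along curved leaves and the Gibbs property is lost. We replace it by a Hölder continuous density. The factorisation then shows that a long thin rectangle carries almost the same mass in each of its rows.

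### 1.2 Statement of the Main Theorem

#### 1.2.1 The dynamics

Fix an integer $b\ge2$, a number $\lambda\in(1/b,1)$ and a real analytic $\mathbb Z$-periodic function $\phi:\mathbb R\to\mathbb R$. Set
$$W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx),\qquad \alpha=\frac{\log(1/\lambda)}{\log b}\in(0,1).$$
The graph of $W$ is the repeller of the map $(x,y)\mapsto(bx \bmod 1,\ (y-\phi(x))/\lambda)$. Since $W$ is $\alpha$-Hölder, the graph has Hausdorff dimension at most $2-\alpha$.

#### 1.2.2 Conformal dimension

We give the plane the maximum norm. A metric $\mathsf d$ on a set $\Lambda\subset\mathbb R^2$ is *quasisymmetric* if it induces the usual topology and there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$|z-z'|\le t|z-z''|\ \Longrightarrow\ \mathsf d(z,z')\le\eta(t)\,\mathsf d(z,z'').$$
The conformal dimension $\operatorname{Cdim}\Lambda$ is the infimum of $\dim_H(\Lambda,\mathsf d)$ over these metrics.

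#### 1.2.3 Main result and corollaries

**Main Theorem.** *If $W$ is not Lipschitz, then its graph $\Lambda$ over $[0,1]$ satisfies*
$$\operatorname{Cdim}\Lambda=\dim_H\Lambda=2+\frac{\log\lambda}{\log b}.$$

If $W$ is Lipschitz, both dimensions equal one. So the graph is minimal in every case. The theorem contains the dimension formulas of [She, RS], and its proof does not use them.

**Corollary 1.1 (Classical function).** *For every integer $b\ge2$ and every $\lambda\in(1/b,1)$, the graph of $\sum\lambda^n\cos(2\pi b^nx)$ has conformal dimension $2+\log\lambda/\log b$. No quasiconformal map of the plane lowers its dimension.*

Indeed, this function is nowhere differentiable [Har], and quasiconformal maps of the plane are quasisymmetric.

**Corollary 1.2 (Rigidity of the exponent).** *Two graphs as in the Main Theorem with different exponents $\alpha$ are not quasisymmetrically equivalent.*

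### 1.3 Steps of the proof and structure of the paper

Section 2 is geometric. It shows that the graph of a function with a sufficiently regular local time is minimal. The use of a random Cantor set with one piece in each row comes from [Hak, BHL], and the final Hölder inequality is the usual modulus argument.

Section 3 proves the required regularity for $W$. We know no published form of this estimate, so we prove it in full. Three known ideas enter:

- the multiscale use of the Berry–Esseen theorem, due to Hochman [Hoc], whose work also underlies [RS];
- translation invariance obtained from two nearby orbits, as in the exponential drift of Benoist and Quint [BQ];
- the combination of dimension one with Fourier decay, due to Shmerkin [Shm].

Section 4 treats fractional Brownian motion and states some open questions.

## 2 Reduction to the regularity of a local time

### 2.1 A criterion

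**Proposition 2.1.** *Let $f:[0,1]\to\mathbb R$ be continuous, with graph $\Lambda$, and let $0<s<1$. To each closed $b$-adic interval $I$ attach a function $L(I,\cdot)\ge0$ on $\mathbb R$. Assume that it vanishes outside $f(I)$, that it is the sum of the functions attached to the $b$ children of $I$, and that $L([0,1],\cdot)\not\equiv0$. Assume also that for some $\varepsilon\in(0,1)$, uniformly in $I$ and $y$:*

*(a) $L(I,y)\le|I|^{s-o(1)}$ as $|I|\to0$;*

*(b) at most $(|I|/r)^s r^{-o(1)}$ of the $b$-adic intervals $I'\subset I$ of length $r$ have $L(I',y)>0$, as $r\to0$;*

*(c) $|L(I,y)-L(I,y')|=O(|I|^{s+\varepsilon})$ whenever $|y-y'|\le|I|^{1-\varepsilon}$.*

*Then $\operatorname{Cdim}\Lambda\ge1+s$.*

A *chain* is a finite sequence of points. Its *steps* are the distances between consecutive points.

### 2.2 Multi-temporal rectangles

**Lemma 2.2.** *For each $\sigma\in(0,s)$ there is a random nonempty compact set $K\subset\Lambda$ with the following properties. All constants are non-random.*

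1. *For each $\delta>0$ and all sufficiently small $r$, every $z\in K$ is joined to a point at distance at least $r$ by a chain in $K$ with steps at most $\delta r$.*
2. *$K$ meets $O(1/r)$ closed dyadic squares of side $r\le1$.*
3. *Each such square meets $K$ with probability $O(r^\sigma)$.*

*Proof.* Choose $\vartheta>1$ with $\vartheta^2(1-\varepsilon)<1$ and $s':=\vartheta\sigma<s$. Choose $0<\tau<\min\{\varepsilon,(\vartheta-1)(s-s')\}$, and put $r_j=b^{-\lfloor\vartheta^j\rfloor}$. We only consider large $j$.

A rectangle of generation $j$ is a product $I\times J$ of $b$-adic intervals with $|I|=r_{j+2}$ and $|J|=r_j$. Call it *good* if $L(I,y)\ge|I|^{s+\tau}$ for all $y\in J$. Since $|J|\le|I|^{1-\varepsilon}$, (c) shows that it is good as soon as $L(I,y)\ge2|I|^{s+\tau}$ for one $y\in J$. Applying (b) with $I=[0,1]$, we see that good rectangles exist in every large generation.

Let $I\times J$ be good of generation $j$. Take a *row*, that is, a $b$-adic interval $J'\subset J$ of length $r_{j+1}$. Fix $y\in J'$ and put $r=r_{j+3}$, which is comparable to $|I|^\vartheta$. By (b), the intervals $I'\subset I$ of length $r$ with $L(I',y)<2r^{s+\tau}$ contribute at most
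$$2|I|^sr^{\tau-o(1)}\le\tfrac12|I|^{s+\tau}$$
to $L(I,y)$. By (a), the number of the other intervals is at least
$$\tfrac12|I|^{s+\tau}r^{-s+o(1)}\ge(|I|/r)^{s'}.$$
For each of these, $I'\times J'$ is good.

Start from one good rectangle of large generation. In each row of each selected rectangle, select one good rectangle of the next generation, uniformly and independently. Let $K$ be the intersection over $j$ of the unions of the selected rectangles of generation $j$. Good rectangles meet $\Lambda$, so $K\subset\Lambda$. If $R$ is selected, then $K\cap R$ meets every horizontal line that meets $R$.

For property 1, choose $j$ with $r_{j+1}\le2r<r_j$ and a selected rectangle of generation $j$ containing $z$. Move inside it towards its farther end. This can be done with steps at most $r_{j+2}=o(r)$.

For property 2, take $r_{j+1}\le r<r_j$. There are $O(1/r_j)$ selected rectangles of generation $j$, and each meets $O(r_j/r)$ squares.

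For property 3, take $r_{j+3}\le r<r_{j+2}$. The square meets at most four rectangles of generation $j$. Each is selected with probability $O(r_{j+2}^{s'})=O(r^\sigma)$. ∎

### 2.3 The random set cannot be compressed

**Lemma 2.3.** *Let $\mathsf d$ be a quasisymmetric metric on $\Lambda$, and let $0<\kappa<1$. There is $c>0$ such that $\sum_i(\operatorname{diam}_{\mathsf d}E_i)^\kappa\ge c$ for every realisation of $K$ and every cover of it by sets $E_i\subset\Lambda$.*

*Proof.* We first check that property 1 holds for $\mathsf d$. Given $z\in K$ and a small $t>0$, choose $z'\in K$ maximising $r=|z-z'|$ subject to $\mathsf d(z,z')\le t$. Then $r>0$, because $z$ is not isolated in $K$. Also $r\to0$ uniformly as $t\to0$.

Take a chain $(z_i)$ in $K$ from $z$, with Euclidean steps at most $\delta r$, stopped when first $|z_i-z|>r$. Its last point is at $\mathsf d$-distance more than $t$ from $z$. Every earlier point $z_i$ satisfies $\mathsf d(z,z_i)\le\eta(1)t$, and is at Euclidean distance at least $r/2$ from $z$ or from $z'$. Hence
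$$\mathsf d(z_i,z_{i+1})\le\eta(2\delta)(1+\eta(1))\,t.$$
The factor in front of $t$ tends to zero with $\delta$, which proves the claim.

Now choose an integer $h$ with $\log h/\log(5h)\ge\kappa$, and put $\delta=1/(5h)$. By the claim there is a non-random $t_0$ with the following property. For $t\le t_0$ and $z\in K$, there are points $z_0,\dots,z_{h-1}\in K$ with
$$5i\delta t\le\mathsf d(z,z_i)\le(5i+1)\delta t.$$
The closed $\mathsf d$-balls of radius $\delta t$ about these points lie in the ball of radius $t$ about $z$. They are at mutual distance at least $2\delta t$.

Iterating gives a probability measure on $K$ with mass $h^{-l}$ on each of $h^l$ balls at mutual distance at least $2\delta^lt_0$. A set of $\mathsf d$-diameter $t$ therefore has mass at most $h(t/t_0)^\kappa$. Take $c=t_0^\kappa/h$. ∎

### 2.4 Proof of Proposition 2.1

Let $1<p<1+\sigma$ and $q=p/(p-1)$, so that $\sigma(q-1)>1$. Write $\pi(Q)=\mathbb P(K\cap Q\ne\emptyset)$. By properties 2 and 3, the sum of $\pi(Q)^q$ over the dyadic squares of side $r$ is $O(r^{\sigma(q-1)-1})$. So $\sum_Q\pi(Q)^q<\infty$, where the sum runs over all dyadic squares of side at most $2\operatorname{diam}\Lambda$.

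Let $(E_i)$ be a finite cover of $\Lambda$ by nonempty relatively open sets. Each $E_i$ meets at most nine closed dyadic squares $Q$ with side in $[\operatorname{diam}E_i,2\operatorname{diam}E_i)$. For each of them, quasisymmetry gives
$$\operatorname{diam}_{\mathsf d}(Q\cap\Lambda)\le2\eta(6)\operatorname{diam}_{\mathsf d}E_i.$$
Let $\mathcal Q$ be the set of all these squares. Apply Lemma 2.3 to those which meet $K$, take expectations, and use Hölder's inequality:
$$c\le\sum_{Q\in\mathcal Q}\pi(Q)\operatorname{diam}_{\mathsf d}(Q\cap\Lambda)^\kappa\le C\Big(\sum_i(\operatorname{diam}_{\mathsf d}E_i)^{\kappa p}\Big)^{1/p}.$$
Since $\Lambda$ is compact, this gives $\dim_H(\Lambda,\mathsf d)\ge\kappa p$. Finally let $\kappa\to1$, $p\to1+\sigma$ and $\sigma\to s$. ∎

## 3 Merging orbits, density of the projected measure

From now on $W$ is not Lipschitz. We put $s=1-\alpha$ and $\gamma=1/(b\lambda)=b^{-s}$. Constants $c,C$ depend only on $b,\lambda,\phi$, and $\|\cdot\|$ is the supremum norm on $[0,1]$. We write $\mathbf H$ and $\mathbf I$ for Shannon entropy and mutual information.

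### 3.1 Leaves and their growth rate

Let $\Sigma=\{0,\dots,b-1\}$. For $\omega\in\Sigma^{\mathbb N}$ put
$$S(x,\omega)=-\sum_{n\ge1}\gamma^n\phi'\Big(\frac{x+\omega_1+b\omega_2+\dots+b^{n-1}\omega_n}{b^n}\Big).$$
A *leaf* is a function $\ell$ with $\ell'=S(\cdot,\omega)$ for some $\omega$. These are the strong unstable curves used in [Led]. Their derivatives are holomorphic and bounded by a common constant $A$ on a fixed complex neighbourhood $\Omega$ of $[0,1]$. So each derivative of order at least one is bounded on $[0,1]$, uniformly over leaves.

For $i\in\Sigma$, the function $\ell_i(x)=\lambda^{-1}(\ell-\phi)\big((x+i)/b\big)$ is the leaf with sequence $i\omega$. For $w\in\Sigma^n$ put $\ell_w=(\cdots(\ell_{w_1})_{w_2}\cdots)_{w_n}$, $x_w=\sum w_ib^{-i}$ and $I_w=[x_w,x_w+b^{-n}]$. Then
$$(W-\ell_w)(x)=\lambda^{-n}(W-\ell)(x_w+b^{-n}x),\qquad(\ell_w-\tilde\ell_w)(x)=\lambda^{-n}(\ell-\tilde\ell)(x_w+b^{-n}x).\tag{1}$$

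Fix a leaf $\ell^\circ$. For a word $d$, let $G_d=\ell^\circ_d-\ell^\circ_d(0)$. By (1), if $w$ ends with $d$, then
$$\|(\ell_w-G_d)'\|\le2A\gamma^{|d|}.\tag{2}$$
So the last letters of $w$ determine the shape of $\ell_w$ up to a small error. We call $\ell_w(0)$ its *height*.

Let $B=1+(A+\|\phi\|)/(1-\lambda)$. If $|\ell(0)|>B$, then $|\ell_i(0)|>B$ for every $i$, and $|W-\ell|>1$ on $[0,1]$. Define
$$Z_n(\ell)=\{w\in\Sigma^n:|\ell_w(0)|\le B\},\qquad z_n=\max_\ell\#Z_n(\ell).$$
A prefix of length $j$ of a word of $Z_n(\ell)$ lies in $Z_j(\ell)$. So $z_{n+m}\le z_nz_m$, and there is $g$ such that
$$e^{gn}\le z_n\le e^{gn+o(n)}.$$
For fixed $\ell$, the $b^n$ heights $\ell_w(0)$ lie in an interval of length $O(\lambda^{-n})$. Translating $\ell$, we get $g\ge\log(b\lambda)>0$. Translation also shows that replacing $B$ by a larger constant changes $z_n$ by a bounded factor.

### 3.2 Two consequences of analyticity

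We use the following part of [RS, Theorem A]: *if $\phi$ is $C^5$ and $W$ is not Lipschitz, then $S(\cdot,\omega)\not\equiv S(\cdot,\tilde\omega)$ whenever $\omega\ne\tilde\omega$.* For the cosine this is immediate, since the coefficient of $S(\cdot,\omega)$ at frequency $b^{-n}$ determines $\omega_1,\dots,\omega_n$.

**Lemma 3.1.** *There is $N\ge1$ with the following property. If $\omega_1\ne\tilde\omega_1$ and $F=S(\cdot,\omega)-S(\cdot,\tilde\omega)$, then there are at most $N$ points $\zeta_l\in\Omega$ such that*
$$c\prod_l|x-\zeta_l|\le|F(x)|\le C\prod_l|x-\zeta_l|\qquad(x\in[0,1]).$$
*In particular, $\sup_I|F|\ge c|I|^N$ for every interval $I\subset[0,1]$.*

*Proof.* These functions $F$ form a compact family of nonzero holomorphic functions. Given one of them, surround $[0,1]$ by a contour in $\Omega$ on which it does not vanish. By Rouché's theorem, nearby members of the family have the same number of zeros inside the contour, and these zeros stay away from it. Divide by the corresponding polynomial, and apply the maximum principle to the quotient and its reciprocal. Compactness makes the bounds uniform. ∎

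**Lemma 3.2.** *There is $\beta\in(0,1)$ such that $\big|\int_0^1e^{i\xi(W-\ell)}dx\big|\le C|\xi|^{-\beta}$ for every leaf $\ell$ and every $\xi\ne0$.*

*Proof.* By (1) and the Cauchy–Schwarz inequality, the square of the left side is at most
$$b^{-2j}\sum_{w,w'\in\Sigma^j}\Big|\int_0^1e^{i\xi\lambda^j(\ell_w-\ell_{w'})}dx\Big|.$$
The diagonal contributes $b^{-j}$. If $w\ne w'$ have longest common suffix $v$, then
$$(\ell_w-\ell_{w'})'(x)=\gamma^{|v|}F(x_v+b^{-|v|}x)$$
with $F$ as in Lemma 3.1. Outside at most $N$ intervals of length $2b^{-j}$, this derivative has modulus at least $cb^{-(2N+1)j}$. Integration by parts bounds the integral by $Cb^{-j}+Cb^{(4N+3)j}/|\xi|$. For $|\xi|\ge1$, choose $j$ so that $b^{(4N+4)j}$ is comparable to $|\xi|$. ∎

### 3.3 A flattening lemma

The next lemma says that a distribution which is almost invariant under a rich set of translations has almost full entropy. For integers $x$ and $M\ge2$, write $x^{(j)}=\lfloor x/M^j\rfloor$.

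**Lemma 3.3.** *There is an absolute constant $C_1$ with the following property. Given integers $M\ge2$, $R\ge8$ and $\tau\in(0,1/6)$, there is $\varepsilon_1>0$ such that the following holds for all $J\ge1/\varepsilon_1$. Let $y,\theta$ be integer random variables with finitely many values, with $0\le\theta<M^J$. Assume that*

- *for $1\le j\le J$, given $\theta^{(j)}$, the variable $\theta^{(j-1)}$ takes at most $R$ values;*
- *$\mathbf H(\theta)\ge(1-\tau)J\log R$;*
- *$\mathbf I(y;\theta)\le\varepsilon_1J$ and $\mathbf I(y+\theta;\theta)\le\varepsilon_1J$.*

*Then $\mathbf H(y)\ge(1-6\tau)J\log M-C_1J$.*

*Proof.* Call a value of $\theta^{(j)}$ *poor* if, given this value, $\theta^{(j-1)}$ has entropy less than $\frac12\log R$. Let $\pi_j$ be the probability that $\theta^{(j)}$ is poor. The first two assumptions give $\sum_j\pi_j\le2\tau J$.

Given a value which is not poor, the next digit has entropy at least $\frac12\log8>\log2$. So it is not concentrated on two adjacent values. It follows that any variable in $[0,1)$ having this as its first base-$M$ digit has variance at least some $v=v(M)>0$. Choose an even integer $r$ with $rv/2\ge M^2$, and an integer $h\ge1$ with $M^h\ge r$.

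Construct a Markov chain $(y_i,\theta_i)_{1\le i\le r}$, each term distributed as $(y,\theta)$, as follows:

- for even $i$, resample conditionally on $y_i+\theta_i=y_{i-1}+\theta_{i-1}$;
- for odd $i>1$, resample conditionally on $y_i=y_{i-1}$.

Then $y_r=y_1+U$, where $U=\sum_i(-1)^{i-1}\theta_i$. Moreover
$$\mathbf H(\theta_i\mid y_1,\theta_1,\dots,\theta_{i-1})\ge\mathbf H(\theta)-\varepsilon_1J.$$
Hence the law of $(y_1,\theta_1,\dots,\theta_r)$ has relative entropy at most $r\varepsilon_1J$ with respect to the product of its marginals.

For $h\le j\le J$, let $\mathcal H_j=(y_1,\theta_1^{(j)},\dots,\theta_r^{(j)})$. Let $\xi_i\in[0,1)$ be the fractional part of $\theta_i/M^j$, truncated to $h$ digits. On an atom of $\mathcal H_j$, compare the law of $(\xi_1,\dots,\xi_r)$ with the product over $i$ of the laws of $\xi_i$ given $\theta_i^{(j)}$ alone. Let $D_j$ be the relative entropy of the first law with respect to the second. The chain rule gives
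$$\sum_j\mathbb ED_j\le hr\varepsilon_1J.$$

Put $\Xi=\sum_i(-1)^{i-1}\xi_i$, and consider an atom on which at most half of the $\theta_i^{(j)}$ are poor. Under the product law, $\Xi$ has variance $\sigma^2\ge M^2$. By the Berry–Esseen theorem every unit interval has probability $O(1/\sigma)$, so $\mathbf H(\lfloor\Xi\rfloor)\ge\log\sigma-O(1)$. The variance also gives $\mathbf H(\lfloor\Xi/M\rfloor)\le\log(\sigma/M)+O(1)$. Therefore
$$\mathbf H(\lfloor\Xi\rfloor)-\mathbf H(\lfloor\Xi/M\rfloor)\ge\log M-O(1),$$
with an absolute constant. By Pinsker's inequality and continuity of entropy, the same holds for the true conditional law if $D_j\le\delta$, for some $\delta=\delta(M,r,h)>0$.

On the atom, $U/M^j$ differs by at most one from $\Xi$ plus a fixed integer. So on such an atom
$$\mathbf H(U^{(j)}\mid U^{(j+1)})\ge\log M-C_1.$$
More than half of the $\theta_i^{(j)}$ are poor with probability at most $2\pi_j$. If $\varepsilon_1$ is small, then $h\le\tau J$ and $\sum_j\mathbb P(D_j>\delta)\le\tau J$. Hence
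$$\mathbf H(y)\ge\mathbf H(U\mid y_1)\ge\sum_{j=h}^J\mathbf H(U^{(j)}\mid U^{(j+1)},\mathcal H_j)\ge(1-6\tau)J\log M-C_1J.\qquad∎$$

### 3.4 The heights have full entropy

Fix an integer $P$ with $\gamma^P\le\lambda^3$, that is, $sP\ge3\alpha$. Given $k$, a leaf $\ell$ and a word $w$, put
$$Y(w)=\lfloor\lambda^{-k}\ell_w(0)\rfloor,\qquad d(w)=\text{the last }Pk\text{ letters of }w.$$

**Proposition 3.4.** *For every $\tau>0$ there are $\varepsilon>0$ and an integer $T\ge P$ such that the following holds for all large $k$, all $n\in[Tk,2Tk]$ and all leaves $\ell$. If $w$ is a random word in $Z_n(\ell)$ and none of its values has probability above $e^{-gn+\varepsilon k}$, then*
$$\mathbf H(Y\mid d)\ge(1-\tau)k\log(1/\lambda).$$

*Proof.* It is enough to obtain the factor $1-C\tau$ for small $\tau$. The parameters are chosen in this order: $\tau$, an integer $m$ (in Step 5), $\varepsilon\le1$, $T$, and finally $k$. Note that $\log z_j=gj+o(k)$ uniformly for $j\le n$. We write $w(i,j]$ for $w_{i+1}\dots w_j$.

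*Step 1: two merging words.* Fix integers $Q>Q_0$ with $gQ_0\ge2\log b+2$ and $\gamma^{Q-Q_0}\le\lambda^{Q_0+1}$. The entropy of $Y$ given the last $Q^iPk$ letters is nonincreasing in $i$ and lies in $[0,k\log b]$. So if $T$ is large in terms of $\varepsilon$, there is an integer $t\in[Pk,n/Q]$ such that, with $q=n-t$ and $p_0=n-Qt$,
$$\mathbf I\big(Y;w(p_0,q]\,\big|\,w(q,n]\big)\le\varepsilon k.\tag{3}$$

Let $\tilde w$ be a copy of $w$, conditionally independent of it given $(w(q,n],Y)$. This pair of conditioning variables takes at most $Cb^{2t}$ values. A given suffix of length $Q_0t$ has probability at most $z_{n-Q_0t}\,e^{-gn+\varepsilon k}$. Hence $w$ and $\tilde w$ share their last $Q_0t$ letters with probability at most
$$Cb^{2t}z_{n-Q_0t}\,e^{-gn+\varepsilon k}=o(1).$$
We call this event *exceptional*.

*Step 2: the time at which the leaves become close.* Outside the exceptional event, let $p\le q$ be the last index with $w_p\ne\tilde w_p$. For $p\le j\le n$ put
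$$\ell^j=\ell_{w(0,j]},\qquad\tilde\ell^j=\ell_{\tilde w(0,j]},\qquad\Delta_j=G_{w(p_0,j]}-G_{\tilde w(p_0,j]}.$$
By (2) and the choice of $Q$,
$$\ell^j=\ell^j(0)+G_{w(p_0,j]}+O(\lambda^{n+k-j}),\tag{4}$$
and likewise for $\tilde\ell^j$. Lemma 3.1 applies to $F=\Delta_p'$, and
$$\Delta_j'(x)=\gamma^{j-p}F(x_{w(p,j]}+b^{p-j}x).\tag{5}$$

Let $a_0$ be the first $j\ge p$ such that $\|\Delta_j'\|\le\lambda^{n-j}$. By (5), this inequality persists for larger $j$. The bounds $c|I|^N\le\sup_I|F|\le C$ show that, for large $k$, the time $a_0$ exists, $a_0>p$, and
$$b^{-(N+1)(a_0-p)}\le C\lambda^{n-p},\qquad n-a_0\ge s(n-p)-C\ge3\alpha k-C.\tag{6}$$
Put $j_0=\lceil\tau\alpha k\rceil$ and $a_1=a_0+j_0$. On the exceptional event, set $p=q$ and $a_0=a_1=n$.

Let $a$ be either $a_0$ or $a_1$, and let $u=w(a,n]=\tilde w(a,n]$. Since $Y(w)=Y(\tilde w)$, (1) and (4) give
$$\tilde\ell^a(0)=\ell^a(0)+\Delta_a(x_u)+O(\lambda^{n+k-a}).\tag{7}$$
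In particular $\|\ell^a-\tilde\ell^a\|\le C\lambda^{n-a}$.

*Step 3: the common future is almost independent of each past.* In this step all entropies are conditioned on $(p,a)$, which changes them by $O(\log k)$. We write $\lesssim$ and $\gtrsim$ for inequalities up to $O(\varepsilon k)+o(k)$. We have $\mathbf H(w)\gtrsim gn$ and $\mathbf H(w(0,a])\lesssim g\,\mathbb Ea$, and the same holds for $\tilde w$. Thus
$$\mathbf H(u\mid w(0,a])\gtrsim g\,\mathbb E|u|,\qquad\mathbf H(u\mid\tilde w(0,a])\gtrsim g\,\mathbb E|u|.\tag{8}$$

Let $\mathcal C$ consist of the word $w(p,a]$ and the integers $\lfloor\lambda^{a-n}(\tilde\ell^a)^{(i)}(0)\rfloor$, $0\le i\le N$, where $(i)$ denotes the $i$th derivative. It is a function of $\tilde w(0,a]$.

Consider any two leaves obtained by applying the word $w(p,a]$ to other leaves. By (1) and (6), their derivatives of order $N+1$ differ by $O(\lambda^{n-a})$. So they are within $O(\lambda^{n-a})$ of each other on $[0,1]$ if and only if their Taylor coefficients of order at most $N$ are. This has two consequences, both trivial when $a=n$:

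- given $w(0,a]$, the variable $\mathcal C$ takes boundedly many values;
- given $\mathcal C$, the leaf $\tilde\ell^a$ is known up to $O(\lambda^{n-a})$, so $u$ takes at most $Cz_{n-a}$ values.

The second fact and (8) give $\mathbf I(\tilde w(0,a];u\mid\mathcal C)\lesssim0$. Put $\tilde D=\tilde w(p_0,a]$. Since $(\mathcal C,u)$ determines $w(q,n]$, we obtain
$$\mathbf H(\tilde D\mid w(0,a])\lesssim\mathbf H(\tilde D\mid\mathcal C)\lesssim\mathbf H(\tilde D\mid\mathcal C,u)\le\mathbf H\big(\tilde w(p_0,q]\,\big|\,w(q,n]\big).$$
On the other hand, $(\tilde D,w)$ determines $\tilde w(p_0,q]$. By conditional independence and (3),
$$\mathbf H(\tilde D\mid w)\gtrsim\mathbf H\big(\tilde w(p_0,q]\,\big|\,w(q,n],Y\big)\gtrsim\mathbf H\big(\tilde w(p_0,q]\,\big|\,w(q,n]\big).$$
Subtracting gives $\mathbf I(\tilde D;u\mid w(0,a])\lesssim0$. The same holds with $w$ and $\tilde w$ exchanged.

Now let
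$$\mathcal A_a=\big(p,\ a,\ w(p_0,a],\ \tilde w(p_0,a],\ \lfloor\lambda^{a-n}\ell^a(0)\rfloor\big).$$
Its last entry is determined by $w(0,a]$, and up to boundedly many values by $\tilde w(0,a]$. Together with (8), this shows that
$$\mathbf H(u\mid w(0,a],\mathcal A_a)\gtrsim g\,\mathbb E|u|,\qquad\mathbf H(u\mid\tilde w(0,a],\mathcal A_a)\gtrsim g\,\mathbb E|u|.$$

On an atom of $\mathcal A_a$, the leaf $\ell^a$ is known up to $O(\lambda^{n-a})$, by (4). So on the atom,
$$\text{each prefix of }u\text{ has at most }Cz_j\text{ possible continuations by }j\text{ letters}.\tag{9}$$
In particular, on every atom the entropy of $u$ is at most $g|u|+o(k)$. By Markov's inequality, atoms of total probability $1-O(\sqrt\varepsilon)$ are *regular*, in the sense that on them
$$\mathbf I(u;w(0,a])\le\sqrt\varepsilon k,\qquad\mathbf I(u;\tilde w(0,a])\le\sqrt\varepsilon k,\qquad\mathbf H(u(0,j])\ge gj-2\sqrt\varepsilon k\quad(j\le|u|).\tag{10}$$
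For the last inequality we used (9) to bound the entropy of the rest of $u$.

*Step 4: tangencies are rare.* Say that a *tangency* occurs if one of the points $\zeta_l$ attached to $F$ lies within $b^{p-a_1}$ of $I_{w(p,a_1]}$. On a non-exceptional atom of $\mathcal A_{a_0}$, the function $F$ is fixed, and a tangency confines $w(a_0,a_1]$ to at most $4N$ words. If the atom is regular, this word has entropy at least $gj_0-2\sqrt\varepsilon k$ and takes at most $Cz_{j_0}$ values. So a tangency has conditional probability $O(\sqrt\varepsilon/\tau)$.

From now on $a=a_1$. If $\varepsilon$ is small, then with probability at least $1-\tau$ the atom of $\mathcal A_a$ is non-exceptional, regular and free of tangency. Fix such an atom.

By Lemma 3.1 and (5), $|\Delta_a'|$ varies by a bounded factor on $[0,1]$. Put $\kappa=\Delta_a(1)$. Then $\Theta=\Delta_a/\kappa$ is an increasing bi-Lipschitz bijection of $[0,1]$, with constant $C$.

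For $x\in I_{w(p,a_0-1]}$ and $x'\in I_{w(p,a]}$, we have $|x-\zeta_l|\le2b^{j_0+1}|x'-\zeta_l|$. Since $\|\Delta'_{a_0-1}\|>\lambda^{n-a_0+1}$, it follows that
$$|\kappa|\ge c\,b^{-(N+1)j_0}\lambda^{n-a}.\tag{11}$$

*Step 5: flattening.* Put $M=b^m$ and $J=\lfloor(\alpha k-(N+1)j_0)/m\rfloor$. By (6), $mJ\le|u|$. By (11), $|\kappa|M^{-J}\ge c\lambda^{n+k-a}$. On our atom define
$$y=\Big\lfloor\frac{M^J\ell^a(0)}{\kappa}\Big\rfloor,\qquad\tilde y=\Big\lfloor\frac{M^J\tilde\ell^a(0)}{\kappa}\Big\rfloor,\qquad\theta=\big\lfloor M^J\Theta(x_{u(0,mJ]})\big\rfloor.$$
By (7), $\tilde y=y+\theta+O(1)$. So (10) gives
$$\mathbf I(y;\theta),\ \mathbf I(y+\theta;\theta)\le\sqrt\varepsilon k+C,\qquad\mathbf H(\theta)\ge gmJ-2\sqrt\varepsilon k-C.$$
By (9) and the bi-Lipschitz bound, given $\theta^{(j)}$ the variable $\theta^{(j-1)}$ takes at most $R=\lceil Cz_m\rceil$ values.

Choose $m$ so large that $R\ge8$, $gm\ge(1-\tau/2)\log R$ and $C_1\le\tau\log M$. For $\varepsilon$ small enough, Lemma 3.3 applies and gives
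$$\mathbf H(y)\ge(1-7\tau)J\log M\ge(1-C\tau)k\log(1/\lambda).$$

By (1) and (4), on the atom the pair $(u,Y)$ determines $y$ up to boundedly many values. Thus on the atom
$$\mathbf H(Y\mid u)\ge\mathbf H(y\mid u)-C\ge\mathbf H(y)-\sqrt\varepsilon k-C.$$
Finally, $(\mathcal A_a,u)$ determines $d(w)$, so $\mathbf H(Y\mid d)\ge\mathbf H(Y\mid\mathcal A_a,u)$. Averaging over the atoms completes the proof. ∎

**Corollary 3.5.** *We have $g=\log(b\lambda)$. Moreover, for every $\tau\in(0,1)$ there are $\varepsilon>0$ and $T$ such that the following holds for large $k$, all $n\in[Tk,2Tk]$ and all leaves $\ell$. If $V_d\subset\mathbb Z$, $d\in\Sigma^{Pk}$, are sets with $\#V_d\le\lambda^{-(1-\tau)k}$, then*
$$\#\{w\in Z_n(\ell):Y(w)\in V_{d(w)}\}\le(b\lambda)^ne^{-\varepsilon k}.$$

*Proof.* Take $n=Tk$, choose $\ell$ with $\#Z_{n+k}(\ell)=z_{n+k}$, and let $wv$ be uniform in this set, with $|v|=k$. Each value of $w$ has probability at most $z_k/z_{n+k}\le e^{-gn+o(k)}$, so Proposition 3.4 applies to $w$. By (1) and (2), the pair $(d,v)$ determines $Y$ up to boundedly many values. Hence
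$$k\log b\ge\mathbf H(v\mid d)\ge\mathbf H(Y\mid d)+\mathbf H(v\mid w)-C\ge(1-\tau)k\log(1/\lambda)+gk-o(k).$$
As $\tau$ is arbitrary, $g\le\log(b\lambda)$.

For the second statement, apply Proposition 3.4 with $\tau/2$. If the set were larger than stated, its uniform distribution would satisfy the hypothesis of the proposition and violate its conclusion. ∎

### 3.5 The density of the projected measure

Fix a smooth function $\psi\ge0$, supported in $[-1,1]$, with integral one. Put
$$\rho_n(\ell)=\int_0^1\lambda^{-n}\psi\big(\lambda^{-n}(W-\ell)(x)\big)\,dx.$$
This is the normalised mass of the graph in a strip of width about $\lambda^n$ around $\ell$. It vanishes when $|\ell(0)|>B$. Cutting the strip along the cylinders and using (1) gives the two-time factorisation
$$\rho_{n+k}(\ell)=(b\lambda)^{-n}\sum_{w\in\Sigma^n}\rho_k(\ell_w).\tag{12}$$
Since $z_n=(b\lambda)^ne^{o(n)}$, the case $k=0$ gives
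$$\rho_n(\ell)\le e^{o(n)},\qquad|\rho_n(\ell)-\rho_n(\tilde\ell)|\le e^{o(n)}\lambda^{-n}\|\ell-\tilde\ell\|.\tag{13}$$
Let $\delta_n=\rho_{n+1}-\rho_n$. It also satisfies (12). By (2), (13) and the choice of $P$, for large $k$,
$$\big|\delta_k(\ell_w+y)-\delta_k(G_{d(w)}+\ell_w(0)+y)\big|\le\lambda^k.\tag{14}$$

**Lemma 3.6.** *There is $c>0$ such that $\int_{\mathbb R}|\delta_j(\ell+y)|\,dy\le e^{-cj}$ for all large $j$ and all leaves $\ell$.*

*Proof.* Use Corollary 3.5 with $\tau=\beta$, the exponent of Lemma 3.2. Write $j=n+k$ with $n\in[Tk,2Tk]$. By (12), the integral equals
$$b^{-n}\int\Big|\sum_{w\in\Sigma^n}\delta_k(\ell_w+y)\Big|\,dy.$$
Group the words according to $\lfloor\ell_w(0)\rfloor$. There are $O(\lambda^{-n})$ groups. So it suffices to bound the integral of the sum over one group $E$ by $(b\lambda)^ne^{-ck}$. After translating $\ell$, we may assume that the heights in $E$ lie in $[0,1)$. Then $E\subset Z_n(\ell)$, and only $|y|\le B+1$ contributes.

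Let $N_d$ be the number of $w\in E$ with $d(w)=d$. Call $w\in E$ *heavy* if more than $N_{d(w)}\lambda^{(1-\beta)k}$ words of $E$ have the same pair $(d,Y)$ as $w$. For each $d$ there are at most $\lambda^{-(1-\beta)k}$ heavy values of $Y$. By Corollary 3.5 there are at most $(b\lambda)^ne^{-\varepsilon k}$ heavy words. Each contributes at most $2$ to the integral.

For the other words we use (14), at a total cost of $Cz_n\lambda^k$. For each $d$, let $\nu_d$ be the sum of the unit masses at their heights. It remains to bound
$$\Phi_d(y)=\int\delta_k(G_d+t+y)\,d\nu_d(t).$$
Up to sign conventions, the Fourier transform of $\Phi_d$ is the product of $\hat\nu_d(\xi)$, of the integral in Lemma 3.2 for the leaf $G_d$, and of $\hat\psi(\lambda^{k+1}\xi)-\hat\psi(\lambda^k\xi)$. The last factor is a Schwartz function of $\lambda^k\xi$ which vanishes at zero. Thus
$$\int|\Phi_d|^2\le C\lambda^{2\beta k}\int\frac{|\hat\nu_d(\xi)|^2}{1+|\lambda^k\xi|^2}\,d\xi\le C\lambda^{(2\beta-1)k}\iint e^{-|t-t'|/\lambda^k}\,d\nu_d\,d\nu_d\le CN_d^2\lambda^{\beta k}.$$
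The last step holds because $\nu_d$ gives mass at most $2N_d\lambda^{(1-\beta)k}$ to any interval of length $\lambda^k$. The support of $\Phi_d$ is bounded, so $\int|\Phi_d|\le CN_d\lambda^{\beta k/2}$. Since $\sum_dN_d\le z_n=(b\lambda)^ne^{o(k)}$, the lemma follows. ∎

**Proposition 3.7.** *The functions $\rho_n$ converge uniformly to a bounded function $\rho$ on the set of leaves. There is $\beta'>0$ such that $|\rho(\ell+y)-\rho(\ell)|\le C|y|^{\beta'}$ for all $\ell$ and $y$.*

*Proof.* By Lemma 3.6 there is $\tau\in(0,1)$ such that $\int|\delta_k(G_d+y)|\,dy\le\lambda^{4\tau k}$ for all $d$ and all large $k$. Let $V_d$ be the set of integers $i$ such that $|\delta_k(G_d+y)|>\lambda^{\tau k}$ for some $y\in[i\lambda^k,(i+1)\lambda^k)$. By (13), each such interval contributes at least $\lambda^{(1+2\tau)k}e^{-o(k)}$ to the integral. So $\#V_d\le\lambda^{-(1-\tau)k}$ for large $k$.

Take $\varepsilon$ and $T$ from Corollary 3.5, and let $n\in[Tk,2Tk]$. In formula (12) for $\delta_{n+k}$, only the words of $Z_n(\ell)$ contribute. At most $(b\lambda)^ne^{-\varepsilon k}$ of them have $Y(w)\in V_{d(w)}$, and for these $|\delta_k(\ell_w)|\le e^{o(k)}$. For the others, (14) gives $|\delta_k(\ell_w)|\le\lambda^{\tau k}+\lambda^k$. Hence
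$$|\delta_{n+k}(\ell)|\le e^{o(k)}\big(e^{-\varepsilon k}+\lambda^{\tau k}+\lambda^k\big).$$
Every large integer can be written as $n+k$ in this way. So $\rho=\lim\rho_n$ exists and $|\rho-\rho_n|\le Ce^{-cn}$, uniformly. For small $|y|$, the Hölder bound follows from this and (13), on choosing $n$ with $\lambda^{2n}$ comparable to $|y|$. For other $y$ it follows from boundedness. ∎

### 3.6 Conclusion

Let $f=W-\ell^\circ$. The map $(x,y)\mapsto(x,y-\ell^\circ(x))$ is bi-Lipschitz, so the graphs of $f$ and $W$ have the same conformal dimension. For $w\in\Sigma^n$ define
$$L(I_w,y)=(b\lambda)^{-n}\rho\big((\ell^\circ+y)_w\big)=|I_w|^s\,\rho(\ell^\circ_w+\lambda^{-n}y).$$
We check the hypotheses of Proposition 2.1.

- Letting $k\to\infty$ in (12) shows that $L$ is additive.
- The function $L([0,1],\cdot)$ has integral one.
- If $\rho(\ell)>0$, then $W-\ell$ has a zero in $[0,1]$. So $L(I,\cdot)$ vanishes outside $f(I)$.
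- Condition (a) holds because $\rho$ is bounded.
- If $L(I_{wv},y)>0$, then $v\in Z_{|v|}((\ell^\circ+y)_w)$. So (b) follows from $z_j=b^{sj+o(j)}$.
- If $|y-y'|\le|I|^{1-\varepsilon}$, Proposition 3.7 gives $|L(I,y)-L(I,y')|\le C|I|^{s+\beta'(s-\varepsilon)}$. This is (c) when $\varepsilon$ is small.

Therefore $2-\alpha=1+s\le\operatorname{Cdim}\Lambda\le\dim_H\Lambda\le2-\alpha$. The Main Theorem is proved. ∎

## 4 Generalizations and open questions

### 4.1 Fractional Brownian motion

Proposition 2.1 needs neither dynamics nor a Markov property. It extends the main theorem of [BHL], which is the case $\alpha=1/2$, to every Hurst index.

**Theorem 4.1.** *Let $X$ be a fractional Brownian motion of index $\alpha\in(0,1)$. Almost surely, its graph over $[0,1]$ has conformal dimension $2-\alpha$.*

*Proof.* Take $b=2$ and $s=1-\alpha$. Almost surely, the oscillation of $X$ on subintervals of $[0,1]$ of length $r$ is at most $r^{\alpha-o(1)}$. This gives the upper bound.

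We use the following classical facts [Pit, Xia]. The process has a jointly continuous local time $L$, and there is $\beta>0$ such that, for every even $q$ and all $y,y'$,
$$\mathbb E|L([0,1],y)-L([0,1],y')|^q\le C_q|y-y'|^{\beta q}.$$
By Kolmogorov's criterion, the $\beta/2$-Hölder seminorm of $L([0,1],\cdot)$ on a unit interval has all its moments bounded, uniformly in the interval.

For $I=[t,t+r]$, the function $y\mapsto r^{-s}L(I,X(t)+r^\alpha y)$ has the same law as $L([0,1],\cdot)$. By the Borel–Cantelli lemma, almost surely and for all dyadic $I$, this function is supported in $|y|\le r^{-o(1)}$ and has Hölder seminorm at most $r^{-o(1)}$ on unit intervals. This gives (a) and (c).

For (b), fix a dyadic interval $I$, a dyadic length $r\le|I|$ and a level $y$. Let $\mathcal N$ count the points $t\in I\cap r\mathbb Z$ with $|X(t)-y|\le r^\alpha$. In the moving average representation of $X$, conditionally on the noise up to time $t$, the variable $X(t+ir)$ is Gaussian with variance $c(ir)^{2\alpha}$. So it lies within $r^\alpha$ of $y$ with conditional probability at most $Ci^{-\alpha}$. Summing successively over the times gives
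$$\mathbb E\mathcal N^q\le C_q(|I|/r)^{sq}\qquad\text{for every integer }q\ge1.$$
By the Borel–Cantelli lemma, almost surely $\mathcal N\le(|I|/r)^sr^{-o(1)}$ for all $I$ and all $y\in r^\alpha\mathbb Z$ with $|y|\le1/r$. Together with the oscillation bound, this proves (b). Proposition 2.1 now applies. ∎

### 4.2 Other Weierstrass-type functions

The proof uses two features of $W$. The integrality of $b$ gives the exact relations (1). Analyticity gives Lemma 3.1, which separates the leaves with different pasts. For piecewise linear $\phi$, as for the Takagi functions, different pasts may give parallel leaves, and Step 2 of Proposition 3.4 can fail. We do not prove anything in that case, nor for non-integer $b$. For the latter we expect the same answer.

**Conjecture.** *For every real $b>1$ and every $\lambda\in(1/b,1)$, the graph of $\sum\lambda^n\cos(2\pi b^nx)$ over $[0,1]$ has conformal dimension $2+\log\lambda/\log b$.*
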